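\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\swapnumbers
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newcommand{\ali}{\par\medskip\refstepcounter{theo}\noindent\textbf{\thetheo.}\ }

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\Hb}{\mathbf H}
\newcommand{\Zb}{\mathbf Z}
\newcommand{\Yb}{\mathbf Y}
\newcommand{\Gb}{\overline G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\St}{St}
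\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\RigDA}{RigDA}

\title{The Drinfeld tower and the local Langlands correspondence:\\
the case $\ell=p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the compactly supported Hyodo--Kato and de Rham cohomology of the
Drinfeld tower over a finite extension of $\Q_p$, in every dimension, at every
level and in every degree. It realizes the local Langlands and
Jacquet--Langlands correspondences in the same way as $\ell$-adic cohomology.
The main tool is a geometric description of its Jacquet modules.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $K$ is a finite extension of $\Q_p$ with uniformizer $\varpi$ and
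residue field $\F_q$, and $C$ is the completion of an algebraic closure of $K$.
For $d\geq1$ we write $G=G_d=\GL_d(K)$. We write $D=D_d$ for the central division
algebra of invariant $1/d$, with uniformizer $\Pi$, and $W$ for the Weil group of
$K$.

Drinfeld \cite{Dri} constructed a tower $(\M_{Dr,n})_{n}$ of \'etale coverings of
his symmetric space $\Omega^{d-1}$, on whose cohomology $G\times D^\times\times W$
acts. For $\ell\neq p$ its $\ell$-adic cohomology is known, by the global work of
Harris, Harris--Taylor and Boyer \cite{Har,HT,Boy} and the Faltings--Fargues
isomorphism \cite{Far}; see \cite{Dat}. Wang studied the first covering by local
methods. His main theorem \cite[Th\'eor\`eme A]{Wan1} computes the $\rho$-isotypic
part of the cohomology when $\rho$ is a depth zero representation of $D^\times$,
the transfer $\JL(\rho)$ is supercuspidal, and $\ell\neq p$. The other
representations of depth zero are treated in \cite{Wan2}.

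For $\ell=p$, the counterpart of $\ell$-adic cohomology is Hyodo--Kato cohomology,
a rational structure on de Rham cohomology which carries an action of $W$. Here
much less is known. The base $\Omega^{d-1}$ is treated in \cite{SS91,GK05}, and
the tower for $d=2$ by Colmez, Dospinescu and Nizio\l{} \cite{CDN}. For general
$d$, Junger \cite{Jun} proved the de Rham version of Wang's theorem, with the same
two hypotheses on $\rho$ and without the Weil group. Recently the cohomology of
the whole tower was shown to agree with that of the Lubin--Tate tower
\cite{DRC,DN} and to be admissible \cite{DN}. These last results do not say which
representations occur.

This article removes all three hypotheses from Wang's theorem. Let $\ell$ be any
prime, and fix an isomorphism $\overline\Q_\ell\cong\CC$. Let $H_c$ be the
geometric compactly supported cohomology with coefficients in $\overline\Q_\ell$:
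\'etale if $\ell\ne p$, and Hyodo--Kato if $\ell=p$ (see \ref{real}). Put
$\nu=|\det|$. If $\rho$ is an irreducible smooth representation of $D^\times$, then
$\JL(\rho)$ is a generalized Steinberg representation $\St(c_0,\dots,c_{e-1})$,
where $e\mid d$, the representation $c_0$ of $G_{d/e}$ is supercuspidal, and
$c_i=c_0\nu^{-i}$. For $0\le i\le e-1$, let $\pi_i(\rho)$ be the Langlands quotient
of
\[
c_0\times\dots\times c_{i-1}\times\St(c_i,\dots,c_{e-1}).
\]
Thus $\pi_0(\rho)=\JL(\rho)$, and $\pi_{e-1}(\rho)$ is a Speh representation. Put
$\sigma_\rho=\rec(c_0)(\frac{1-d}2)$, where $\rec$ is the unitarily normalized
Langlands correspondence.

\medskip
\noindent\textbf{Theorem A.} (Theorem \ref{main})
\textit{Let $\ell$ be any prime, $\ell=p$ included. Let $n\ge1$, and let $\rho$ be
an irreducible representation of $D^\times/\varpi^\Z(1+\Pi^n\OO_D)$. There are
isomorphisms of $G\times W$-modules
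\[
\Hom_{D^\times}\big(\rho,H_c^{d-1+i}(\M_{Dr,n}/\varpi^\Z)\big)\cong
\begin{cases}
\pi_i(\rho)\otimes\sigma_\rho(-i)&\text{if }0\le i\le e-1,\\
0&\text{otherwise.}
\end{cases}
\]
The monodromy operator vanishes on these groups.}

\medskip
\noindent\textbf{Corollary.}
\textit{The $\rho$-multiplicity space of
$H^{d-1+i}_{\mathrm{dR},c}(\M_{Dr,n,C}/\varpi^\Z)$ is
$\pi_i(\rho)^{\oplus d/e}\otimes_{\overline\Q_p}C$ for $0\le i\le e-1$, and is zero
for all other $i$.}

\medskip
The new case is $\ell=p$. Unlike Wang's proof, ours is not purely local: it starts
from the formula of Harris and Taylor for the alternating sum of the $\ell$-adic
cohomology groups. Motives carry this formula over to $\ell=p$. They do not compare
the individual groups, so the problem is to exclude cancellation between degrees.
We do this by studying the tower at infinite level, denoted $\M_d$.

\medskip
\noindent\textbf{Theorem B.} (Theorem \ref{geom})
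\textit{Let $N\subset G_d$ be the unipotent radical of the standard parabolic
subgroup of type $(b,a)$. There is a perfectoid space $Z$ over $\overline\F_q$ and
an equivariant isomorphism
\[
\M_d/N\cong(\M_b\times Z_C)/D_b^\times .
\]
Every element of $W$ acts locally unipotently on $H_c(Z_C)$.}

\medskip
It follows that, on a Jacquet module of the cohomology, the Weil group acts through
the parameter of the \emph{first} supercuspidal factor. This is a strong
constraint, because unlinked factors can be permuted, and it leaves only the
constituents listed in Theorem A. The hard Lefschetz theorem on a compact quotient
then fixes their degrees. For $\ell\neq p$, the same argument deduces Boyer's
description of the individual groups from the Harris--Taylor formula.

Several ideas come from earlier work. We use the motivic formalism of Scholze
\cite{Sch1,Sch2}, built for questions of independence of $\ell$, and the weight
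structure of Binda, Gallauer and Vezzani \cite{BGV}. Theorem B is a concrete case
of the principle that Hecke operators are compatible with constant terms and
Eisenstein series (cf.\ \cite{Ham}). The argument of \S\ref{building} is modelled
on that of Mieda \cite{Mie} for the Lubin--Tate tower. Compact quotients of the
tower are used in \cite{Har,Dat}, and hard Lefschetz is an ingredient of
\cite{Boy}.

The article is organized as follows. Section 2 sets up a cohomology theory which
applies at infinite level, and proves two statements about it, on unipotence and on
traces. Section 3 contains the geometry of the tower and Theorem B. In \S4.1 we
obtain the supercuspidal part of the cohomology, in \S4.2 the list of the other
constituents, and in \S4.3 their degrees and multiplicities.

\section{On the cohomology of analytic spaces}

We write $\F=\overline\F_q$ for the residue field of $C$, and $C^\flat$ for the tilt
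of $C$. An element $w\in W$ acts on $\F$ by $x\mapsto x^{q^{\deg w}}$, and we put
$|w|=q^{\deg w}$. The Artin map sends $\varpi$ to a geometric Frobenius, so that
$|w|=|\Art^{-1}(w)|$. The Tate twist $(s)$ is the twist by $|\cdot|^s$.

\subsection{Recollections on motives}

\ali A \emph{space} is a partially proper locally spatial diamond over $C$ (or,
equivalently, over $C^\flat$), of finite transcendence dimension and countable at
infinity. The words open, closed and compact refer to its Berkovich topological
space. A quasi-compact separated rigid space is regarded as a compact space through
its canonical compactification.

Let $\T$ be the category of Berkovich motives over $C$ with rational coefficients.
It is invariant under tilting and compactly generated, and its compact objects are
the dualizable ones \cite[\S10]{Sch1}. For a space $X$ with structure map $f$, put
$h(X)=f_*\Q$ and $h_c(X)=f_!\Q$. These agree if $X$ is compact. We use the following
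consequences of the six-functor formalism (\cite[\S\S9, 12]{Sch1},
\cite[\S2]{Sch2}).
\begin{itemize}
\item[(M1)] $h_c$ satisfies excision for a closed subspace and Mayer--Vietoris for
finite closed covers. It commutes with increasing unions of open subspaces.
\item[(M2)] $h_c(X\times Y)=h_c(X)\otimes h_c(Y)$.
\item[(M3)] $h_c$ is contravariant for proper maps, and takes the limit of a tower
of finite \'etale covers to the colimit. It is covariant for partially proper
\'etale maps, with \v Cech descent for surjective ones. For a finite \'etale map,
pullback followed by pushforward is multiplication by the degree.
\item[(M4)] (Poincar\'e duality.) If $X$ is a smooth partially proper rigid space of
pure dimension $r$, then $h_c(X)=\varinjlim_U h(U)^\vee(-r)[-2r]$, where $U$ runs
over the quasi-compact admissible opens of $X$.
\end{itemize}

\ali For a separated $\F$-scheme $V$ of finite type, let $V^\diamond$ be the generic
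fibre of the formal completion of $V\otimes_\F\OO_{C^\flat}$. It is a compact space.
Let $\DA(\F)$ be the category of Voevodsky motives over $\F$ with rational
coefficients. Base change is a monoidal functor $\xi\colon\DA(\F)\to\T$, which takes
the dual of the motive of a smooth $V$ to $h(V^\diamond)$. By \cite[\S11]{Sch1}, the
image of $\xi$ generates $\T$, and for compact $A,B$ we have
\begin{equation}\label{hom}
\Hom_\T(\xi A,\xi B)=\Hom(A,B)\oplus\Hom(A,B(-1)[-1]).
\end{equation}
The second summand is embedded by multiplication with the class of a
pseudo-uniformizer.

Let $\RigDA(C)$ be Ayoub's category of rigid analytic motives with rational
coefficients. The category $\DA(\F)$ is also the category of motives of smooth
formal $\OO_C$-schemes, so the generic fibre defines a functor
$\xi'\colon\DA(\F)\to\RigDA(C)$. Its image again generates, and it satisfies the
same formula \eqref{hom}; see \cite[\S3]{AGV} and \cite[\S4]{BGV}. The following
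comparison is implicit in these references.

\begin{lemma}\label{compare}
\textup{(i)} If $\mathfrak V$ is a smooth affine formal $\OO_C$-scheme with special
fibre $V$, there is a natural isomorphism $h(\mathfrak V_C)\cong h(V^\diamond)$.

\textup{(ii)} There is a monoidal equivalence $\RigDA(C)\cong\T$, compatible with the
action of $W$ on $C$, which takes the dual of the motive of a smooth quasi-compact
rigid space $U$ to $h(U)$. In particular, $h(U)$ is compact.
\end{lemma}

\begin{proof}
(i) Both $\mathfrak V_C$ and $V^\diamond$ map to the arc-sheaf associated with
$A\mapsto V(A^\circ/A^{\circ\circ})$, where $A$ runs over perfectoid $C$-algebras.
By Hensel's lemma, the two maps are, locally on the target, projections from an open
unit polydisc, over $A$ and over $A^\flat$ respectively. By ball invariance, both
induce isomorphisms on $h$.

(ii) The functor $U\mapsto h(U)$ is monoidal and ball invariant, satisfies \'etale
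hyperdescent, and makes the Tate object invertible. It therefore extends to a
contravariant exact monoidal functor on compact rigid motives. These are dualizable.
Composing with duality and extending by colimits, we get a monoidal functor
$\Phi\colon\RigDA(C)\to\T$ which preserves compact objects. By (i),
$\Phi\xi'\cong\xi$. Since $\Phi$ respects the class of a pseudo-uniformizer, the two
versions of \eqref{hom} show that $\Phi$ is fully faithful on a family of compact
generators. It takes this family to a family of compact generators, so it is an
equivalence.
\end{proof}

\subsection{The realizations}

\ali\label{real} Let $U$ be a smooth quasi-compact rigid space over $C$. If
$\ell\ne p$, put $H(U)=H_{\text{\'et}}(U,\overline\Q_\ell)$. If $\ell=p$, let $H(U)$
be the overconvergent Hyodo--Kato cohomology of $U$ \cite{CN1,CN2}, with scalars
extended from $\Q_p^{nr}$ to $\overline\Q_p$. The Hyodo--Kato isomorphism then
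identifies $H(U)\otimes C$ with overconvergent de Rham cohomology.

Both theories extend to monoidal realizations of rigid motives. See \cite{BV} for
$\ell\neq p$, and \cite{Vez}, \cite[\S3]{BKV}, \cite[\S4]{BGV} for $\ell=p$; in
particular the choice of dagger structures plays no role. By Lemma \ref{compare} we
obtain a monoidal homological functor $H$ from $\T$ to graded vector spaces. It
commutes with filtered colimits, and $H(h(U))=H(U)$.

For $w\in W$, transport of structure gives a monoidal isomorphism
$H\cong H\circ w^*$. When $\ell=p$ we make it linear by Fontaine's rule: we compose
it with $\varphi^{-f\deg w}$, where $q=p^f$ and $\varphi$ is the Hyodo--Kato
Frobenius. For any space $X$, put
\[
H_c(X)=H(h_c(X)).
\]
A $w$-semilinear automorphism of $X$ then acts linearly on $H_c(X)$. If $X$ is smooth
and partially proper of dimension $r$, (M4) gives
\begin{equation}\label{PD}
H^i_c(X)=\varinjlim\nolimits_U H^{2r-i}(U)^*(-r).
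\end{equation}
So $H_c(X)$ is the usual compactly supported cohomology, by the usual Poincar\'e
duality (for $\ell=p$ see \cite{GK00,AGN}). In particular, if $\ell=p$ and $X$ is
Stein, then $H_c(X)\otimes C=H_{\mathrm{dR},c}(X)$.

We need only three further properties.
\begin{itemize}
\item[(H1)] If $U$ is a smooth affinoid of dimension $r$, then $H^i(U)=0$ unless
$0\le i\le r$.
\item[(H2)] If $\mathfrak V$ is a smooth affine formal $\Z_p$-scheme and $F$ lifts
the $q$-Frobenius of its special fibre, then $w\in W$ acts on $H(\mathfrak V_C)$ as
$(F^*)^{-\deg w}$.
\item[(H3)] If $Y$ is smooth and projective over $K$, then $H(Y_C)$ satisfies
Poincar\'e duality and hard Lefschetz, compatibly with $W$ and with automorphisms
of~$Y$.
\end{itemize}
For $\ell\neq p$ these are classical (see \cite{Ber} for the first two). For
$\ell=p$, (H1) is read off from the de Rham complex, (H2) holds because
$H(\mathfrak V_C)$ is the Monsky--Washnitzer cohomology of the special fibre, and
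(H3) follows from the comparison with $p$-adic \'etale cohomology \cite{CN2}.

\begin{lemma}\label{torsor}
Let $J$ be a unimodular $p$-adic Lie group acting continuously on a space $Y$.

\textup{(i)} The representation $H_c(Y)$ is smooth.

\textup{(ii)} Suppose that $Y\to X$ is a $J$-torsor. Then $H_c(Y)^{J'}=H_c(Y/J')$ for
every compact open subgroup $J'$. The maps
$\mathrm{vol}(J')\cdot(Y/J'\to X)_!$ define a map $H_c(Y)_J\to H_c(X)$. It is
bijective if $J$ is an increasing union of compact open subgroups, or if the torsor
is induced from a compact open subgroup.
\end{lemma}

\begin{proof}
For $J'$ compact open, the action map $J'\times Y\to Y$ is proper. It gives a map
$H_c(Y)\to C^\infty(J')\otimes H_c(Y)$, which proves (i). The first two assertions
of (ii) follow from (M3). They give bijectivity for compact $J$, and hence for an
induced torsor. Suppose that $J=\bigcup J_m$, and let $q_m\colon Y/J_m\to X$ be the
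projection. Then $\varinjlim q_{m!}\Q\to\Q$ is an isomorphism: after pullback to $Y$
it becomes $\varinjlim\Q[J/J_m]=\Q$. So $H_c(X)$ is the colimit of the
$H_c(Y)^{J_m}$ under the trace maps, which is $H_c(Y)_J$.
\end{proof}

\subsection{Spaces defined over the residue field}

\ali\label{action} Let $S$ be a v-sheaf over $\F$, and put $S_C=S\times_\F\Spd C$. We
let $w\in W$ act semilinearly on $S_C$ by $\mathrm{Frob}_S^{\deg w}\otimes w$ on
functions, where $\mathrm{Frob}_S$ is the absolute $q$-Frobenius. This makes sense
because the two factors agree on $\F$, and it is functorial in $S$. The same formula
defines an action on $V^\diamond$. We call a space $X$ with a semilinear action of
$W$ \emph{unipotent} if each $w$ acts locally unipotently on $H_c(X)$. Local
unipotence is stable under subquotients, extensions and filtered colimits.

\begin{lemma}\label{unipV}
For every separated $\F$-scheme $V$ of finite type, $V^\diamond$ is unipotent.
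\end{lemma}

\begin{proof}
A smooth affine $V$ is open and closed in $V_0\otimes_{\F_p}\F$ for some smooth
affine $\F_p$-scheme $V_0$, and $V_0$ lifts to $\Z_p$. The action of $w$ on
$(V_0\otimes\F)^\diamond$ is the composite of the Galois action and of the power
$\deg w$ of the $q$-Frobenius of $V_0$. By Lemma \ref{compare}(i) and (H2), it is
trivial on cohomology. Mayer--Vietoris gives the lemma for all smooth $V$.

In general we may assume that $V$ is reduced, and we argue by induction on its
dimension. By \cite{dJ} there are a proper map $V'\to V$ with $V'$ smooth, and a
closed subscheme $Y\subset V$, such that the map is finite \'etale and surjective
outside $Y$, and such that $Y$ and its preimage $Y'$ have smaller dimension than $V$.
By properness, $V'^\diamond\setminus Y'^\diamond\to V^\diamond\setminus Y^\diamond$
is finite \'etale and surjective. Its source is unipotent by excision, so its target
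is unipotent by (M3). A second excision finishes the proof.
\end{proof}

\begin{prop}\label{unip}
Let $P$ be the complement of the origin in
$\Spd\F[[t_1^{1/p^\infty},\dots,t_a^{1/p^\infty}]]$. Let $U\subset P$ be a partially
proper open subspace, and $Z\to U$ a torsor under a compact $p$-adic Lie group. Then
$Z_C$ is unipotent.
\end{prop}

\begin{proof}
By Lemma \ref{torsor} we may assume that $Z\to U$ is finite \'etale. The space $P$ is
covered by the charts $\{|t_j|\le|t_i|\text{ for all }j\}$. Let $R\subset U$ be a
rational subset of the $i$-th chart, and put $t=t_i$. Then $R$ is the perfection of
the adic spectrum of $\widehat B[1/t]$, where $\widehat B$ is the $t$-adic completion
of a domain $B$ of finite type over $\F[t]$. By \cite[Prop.~5.4.53]{GR}, finite
\'etale covers of $\widehat B[1/t]$ come from $B^h[1/t]$, where $B^h$ is the
henselization along $t$. So $Z|_R$ comes from a finite \'etale $B_1[1/t]$-algebra,
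for an \'etale $B$-algebra $B_1$ with $B_1/t=B/t$. Let $V$ be the spectrum of the
integral closure of $B_1$ in this algebra. It is of finite type over $\F$, and we
have, compatibly with $W$,
\[
(Z|_R)_C=\{0<|t|<1\}\subset V^\diamond .
\]
The complement is the disjoint union of the closed subspaces $(V/t)^\diamond$ and
$V[1/t]^\diamond$. By Lemma \ref{unipV} and excision, $(Z|_R)_C$ is unipotent.

Mayer--Vietoris extends this first to every quasi-compact open $R\subset U$ contained
in a chart, and then to every quasi-compact open $R\subset U$. Finally, the Berkovich
space of $U$ is an increasing union of open subsets $R\setminus R'$, where
$R'\subset R$ are quasi-compact and $R'$ contains the boundary of $R$. We conclude by
(M1).
\end{proof}

\subsection{A computation of traces}

\begin{prop}\label{trace}
Let $M\in\T$ be compact, let $w\in W$, and let $u\colon w^*M\to M$ be a morphism. The
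alternating trace of the endomorphism $H(M)\cong H(w^*M)\to H(M)$ is a rational
number. It is the same for all primes $\ell$, including $p$.
\end{prop}

\begin{proof}
For Chow motives $A,B$ over $\F$ we have $\Hom(A,B[i])=0$ when $i>0$, and $B(-1)[-2]$
is again a Chow motive. By \eqref{hom}, $\xi$ is fully faithful on Chow motives, and
$\Hom(\xi A,\xi B[i])=0$ for $i>0$. Hence the compact objects of $\T$ carry a bounded
weight structure whose heart consists of the $\xi A$ (\cite[Thm.~4.3.2]{Bon},
\cite{BGV}). For $V$ smooth and projective, the action of \ref{action} gives an
isomorphism $\theta\colon w^*h(V^\diamond)\to h(V^\diamond)$. So $w^*$ preserves the
heart, and thus the weight structure.

If $M'\to M\to M''$ is a weight decomposition, then $\Hom(w^*M',M'')=0$, so $u$
extends to a morphism of triangles. This extension is chosen in $\T$, independently
of $\ell$, and alternating traces are additive in long exact sequences. We may
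therefore assume that $M$ lies in the heart. Extending $u$ by zero on a complementary
summand, and removing Tate twists, which contribute powers of $|w|$, we reduce to
$M=h(V^\diamond)$ with $V$ smooth and projective.

Then $u=\xi(v)\circ\theta$ for a correspondence $v$ on $V$. The map $\theta$ is
induced by a power of the relative Frobenius of $V$, which is natural with respect to
correspondences. So the automorphism of $H(M)$ defined by $\theta$ commutes with $v$.
It is unipotent by Lemma \ref{unipV}. Hence $u$ and $v$ have the same alternating
trace. As $H$ is monoidal, this is the categorical trace of $v$, an element of~$\Q$.
\end{proof}

\section{On the geometry of the Drinfeld tower}

\subsection{Recollections on the tower at infinite level}

\ali Let $\OO(1/d)$ be the stable bundle of rank $d$ and degree $1$ on the
Fargues--Fontaine curve of $K$. Its endomorphism algebra is $D_d$, and its sheaf of
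global sections is $\Spd\F[[t^{1/p^\infty}]]$ \cite[II.2]{FS}. Let $\infty$ be the
divisor defined by $C$. Let $\M_d$ be the space of column vectors
$s={}^t(s_1,\dots,s_d)$ of sections of $\OO(1/d)$ such that
$s_1\wedge\dots\wedge s_d$ has divisor $\infty$. The group $G_d$ acts by matrix
multiplication, $D_d^\times$ acts on each $s_i$, and $W$ acts as in \ref{action}.
Thus the centres of $G_d$ and $D_d^\times$ act in the same way. The other common
convention differs from this one by $g\mapsto{}^tg^{-1}$.

The space $\M_d$ is the common limit of the Drinfeld and Lubin--Tate towers, with
their Weil descent data \cite{Far,SW13,SW20,Wei}. More precisely, the two groups act
freely, and
\[
\M_d/(1+\Pi^n\OO_D)=\M_{Dr,n,C},\qquad
\M_d/(1+\varpi^mM_d(\OO_K))=\M_{LT,m,C}.
\]
The determinant gives a decomposition $\M_d=\coprod_{i\in\Z}\M_d^{(i)}$. An element
$(g,\delta,w)$ shifts the index by the valuation of
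$\det(g)\Nr(\delta)\Art^{-1}(w)$.

The space $X_n=\M_{Dr,n,C}/\varpi^\Z$ descends to a finite \'etale cover of
$\Omega^{d-1}$ over $K$ \cite[Ch.~3]{RZ}. It carries an action of
$\Gb=G/\varpi^\Z$, a group with compact centre.

\ali\label{twist} For an irreducible smooth representation $\rho$ of $D_d^\times$,
put
\[
\Hb_d^j=H_c^{d-1+j}(\M_d)\big(\tfrac{d-1}2\big),\qquad
\Hb^j[\rho]=(\Hb_d^j\otimes\rho^\vee)_{D_d^\times}.
\]
The centre of $G_d$ acts on $\Hb^j[\rho]$ by the central character of $\rho$. If
$\rho$ is trivial on $\varpi^\Z(1+\Pi^n\OO_D)$, then Lemma \ref{torsor} gives
\begin{equation}\label{finitelevel}
\Hb^j[\rho]=\Hom_{D^\times}\big(\rho,H^{d-1+j}_c(X_n)\big)\big(\tfrac{d-1}2\big).
\end{equation}
For an unramified character $\chi$ of $K^\times$, the decomposition of $\M_d$ gives
\begin{equation}\label{chi}
\Hb_d^j\cong\Hb^j_d\otimes\chi\big(\det\cdot\Nr\cdot\Art^{-1}\big).
\end{equation}
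So twisting $\rho$ by $\chi$ twists $\Hb^j[\rho]$ by $\chi$, and we may assume that
$\rho(\varpi)=1$ whenever this is convenient.

\begin{lemma}\label{LT}
The motive $h_c(\M_{LT,m,C}/\varpi^\Z)$ is compact. In particular, $\Hb^j[\rho]$ is
an admissible representation of $G$.
\end{lemma}

\begin{proof}
The deformation ring of level $m$ is the completed local ring, at a closed point $y$
of the special fibre, of an affine scheme of finite type over $\OO_{\breve K}$ with
smooth generic fibre \cite[Prop.~3.2]{Mie}. Our space is a finite disjoint union of
copies of the tube of $y$. This tube is open in a smooth affinoid, and its complement
is a smooth quasi-compact rigid space. Apply excision and Lemma \ref{compare}(ii).
The second assertion follows by Lemma \ref{torsor}.
\end{proof}

\subsection{The link with the Bruhat--Tits building}\label{building}

\begin{prop}\label{finite}
The $G$-module $\Hb^j[\rho]$ has finite length, and vanishes unless $0\le j\le d-1$.
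For $j\ne0$ it has no supercuspidal subquotient.
\end{prop}

\begin{proof}
We use \eqref{finitelevel}. The space $X=X_n$ is an increasing union of smooth
affinoids of dimension $d-1$, so the vanishing follows from \eqref{PD} and (H1).

Let $\tau$ be the reduction map from $X$ to the building of $\mathrm{PGL}_d(K)$. For
a finite subcomplex $B$, the space $X_B=\tau^{-1}(B)$ is a smooth quasi-compact rigid
space. Let $X_\sigma$ be the preimage of the interior of a simplex $\sigma$. By
excision, $H_c(X_\sigma)$ is a finite-dimensional smooth representation of the
stabilizer of $\sigma$, a compact open subgroup of $\Gb$. The filtration by skeleta
gives an equivariant spectral sequence
\[
E_1=\bigoplus\nolimits_\sigma H_c(X_\sigma)\Longrightarrow H_c(X).
\]
Its first page is a finitely generated $\Gb$-module. By Bernstein's noetherianity
theorem, so is $H_c(X)$. As $H_c(X)$ is also admissible, it has finite length.

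There is a similar spectral sequence of finite-dimensional spaces for each $X_B$.
Passing to the inverse limit, we get
\[
E'_1=\prod\nolimits_\sigma H_c(X_\sigma)\Longrightarrow\varprojlim\nolimits_BH(X_B).
\]
This is the linear dual of a spectral sequence of smooth representations, and
restriction defines an equivariant morphism $E\to E'$.

Let $\pi$ be an irreducible supercuspidal representation of $\Gb$. Both $\pi$ and
$\pi^\vee$ are projective and injective, so $\Hom_{\Gb}(\pi,-)$ is exact on smooth
representations and on their linear duals. The matrix coefficients of $\pi$ have
compact support, so every map $\pi\to E_1'$ lands in $E_1$. Therefore
\[
\Hom_{\Gb}(\pi,H^i_c(X))=\Hom_{\Gb}\big(\pi,\varprojlim\nolimits_BH^i(X_B)\big).
\]
The limit may be computed along an exhaustion by affinoids. By (H1), it vanishes for
$i>d-1$.
\end{proof}

\begin{coro}\label{indep}
The class $\sum_j(-1)^j[\Hb^j[\rho]]$, in the Grothendieck group of complex
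$G\times W$-modules of finite length, is the same for all primes $\ell$.
\end{coro}

\begin{proof}
Assume that $\rho(\varpi)=1$, and let $J=1+\varpi^mM_d(\OO_K)$. The operator
$(JgJ,\delta,w)$ on $H_c(\M_{LT,m,C}/\varpi^\Z)$ is the composite of a finite \'etale
pullback, a $w$-semilinear isomorphism and a finite \'etale pushforward. By Lemma
\ref{LT} and Proposition \ref{trace}, its alternating trace is a rational number
independent of $\ell$. Now integrate over $\delta\in D^\times/\varpi^\Z$ against the
character of $\rho^\vee$, and use the linear independence of characters.
\end{proof}

\subsection{The quotient by a unipotent radical}

Let $d=b+a$ with $a,b\ge1$. Let $N$ be the unipotent radical of the upper triangular
parabolic subgroup of $G_d$ with Levi factor $G_b\times G_a$.

\begin{lemma}\label{bundle}
Over a geometric point, let $\OO^a\to\OO(1/d)$ be given by $K$-linearly independent
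sections. This map is injective, and its cokernel is isomorphic to $\OO(1/b)$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the saturation of the image; it has rank $r\le a<d$. Its slopes
are at least $0$, since it is generically generated by sections. They are at most
$1/d$, since $\OO(1/d)$ is semistable. A positive slope of $\mathcal F$ would be at
least $1/r>1/d$. Hence $\mathcal F\cong\OO^r$, by the classification of bundles.
Linear independence forces $r=a$ and $\OO^a\cong\mathcal F$. The cokernel is thus a
bundle of rank $b$ and degree $1$, all of whose slopes are positive. Each of its
stable summands has degree at least $1$, so there is only one.
\end{proof}

\ali Let $U$ be the sheaf over $\F$ of $a$-tuples of sections of $\OO(1/d)$ which are
$K$-linearly independent at every geometric point. As $\mathbb P^{a-1}(K)$ is
compact, $U$ is a partially proper open subspace of the space $P$ of Proposition
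\ref{unip}. By Lemma \ref{bundle}, the universal cokernel $\mathcal Q$ is a vector
bundle which is pointwise isomorphic to $\OO(1/b)$. By \cite[III.4]{FS},
\[
Z=\underline{\mathrm{Isom}}(\mathcal Q,\OO(1/b))\longrightarrow U
\]
is a pro-\'etale $D_b^\times$-torsor. The action of $G_a\times D_d^\times$ on $U$
lifts canonically to $Z$.

\begin{theo}\label{geom}
The space $Z_C$ is unipotent, and there is an $N$-torsor
\[
\M_d\longrightarrow(\M_b\times Z_C)/D_b^\times .
\]
It is equivariant for $G_b$ acting on $\M_b$, for $G_a\times D_d^\times$ acting on
$Z$, and for $W$ acting on both factors.
\end{theo}

\begin{proof}
We have $\det\mathcal Q=\det\OO(1/d)$. Once this line bundle is identified with
$\det\OO(1/b)$, a point of $Z$ has a determinant in $K^\times$. Its valuation splits
$Z$ into a disjoint union of $\OO_{D_b}^\times$-torsors over $U$. So $Z_C$ is
unipotent by Proposition \ref{unip}.

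The quotient $(\M_b\times Z_C)/D_b^\times$ classifies a point $(s_{b+1},\dots,s_d)$
of $U$, together with sections $\bar s_1,\dots,\bar s_b$ of $\mathcal Q$ whose
exterior product has divisor $\infty$. If $s_1,\dots,s_b$ are lifts of the $\bar s_i$
to $\OO(1/d)$, this product is identified with $s_1\wedge\dots\wedge s_d$. Hence
$\M_d$ is exactly the space of such lifts. They exist pro-\'etale locally, because
$H^1(\OO)$ vanishes pro-\'etale locally \cite[II.2]{FS}. Since
$H^0(\OO)=\underline K$, they form a torsor under $M_{b\times a}(K)=N$. The
equivariance under $G_b\times G_a\times D_d^\times$ is clear. The construction takes
place over $\F$ and commutes with absolute Frobenius, so it is also $W$-equivariant.
\end{proof}

\ali Let $\Jac_{b,a}$ be the normalized Jacquet functor along $N$. For an irreducible
representation $\rho$ of $D_d^\times$, put
\[
\Zb^j[\rho]=\big(H^{a+j}_c(Z_C)\otimes\rho^\vee\big)_{D_d^\times}
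\otimes|\Nr|^{-a/2}\nu^{-b/2}.
\]
This is a smooth representation of $D_b^\times\times G_a$, with a commuting, locally
unipotent action of $W$.

\begin{coro}\label{jacquet}
There is an isomorphism of $G_b\times G_a\times W$-modules
\[
\Jac_{b,a}\Hb^j[\rho]\cong\bigoplus_{j'+j''=j}
\big(\Hb_b^{j'}\otimes\Zb^{j''}[\rho]\big)_{D_b^\times}.
\]
\end{coro}

\begin{proof}
The Levi factor multiplies the Haar measure of $N$ by
$\delta_N=\nu^a\otimes\nu^{-b}$. By Lemma \ref{torsor},
$H_c(\M_d)_N=H_c(\M_d/N)\otimes\delta_N$. The $D_b^\times$-torsor $\M_b\times Z_C$ is
induced from the $\OO_{D_b}^\times$-torsor $\M_b^{(0)}\times Z_C$. So Lemma
\ref{torsor} and (M2) give
\[
\Jac_{b,a}H_c(\M_d)=\big(H_c(\M_b)\otimes H_c(Z_C)\big)_{D_b^\times}
\otimes\delta_N^{1/2}.
\]
After the twist $(\frac{d-1}2)$, the first factor becomes
$\Hb_b\otimes\nu^{a/2}(\frac a2)$. By \eqref{chi} this is
$\Hb_b\otimes|\Nr|^{-a/2}$. It remains to tensor with $\rho^\vee$ and take
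$D_d^\times$-coinvariants.
\end{proof}

\section{The cohomology of the tower}

In this section the dimension varies: we consider all the spaces $\M_d$ together.

\subsection{The supercuspidal part}

\ali A \emph{letter} is an irreducible supercuspidal representation $c$ of some
$G_g$, taken up to isomorphism. Its \emph{line} is $\{c\nu^i:i\in\Z\}$. A
\emph{segment} is a set $\Delta=\{c_0,\dots,c_{e-1}\}$ of letters, where
$c_i=c_0\nu^{-i}$; we use the notation $c_i$ for all $i\in\Z$. The irreducible smooth
representations of the groups $D_d^\times$ are the $\rho_\Delta$ defined by
$\JL(\rho_\Delta)=\St(\Delta)$. We write $\Hb^j[\Delta]$ and $\pi_i(\Delta)$ for
$\Hb^j[\rho_\Delta]$ and $\pi_i(\rho_\Delta)$.

A \emph{word} is a nonempty finite sequence of letters. Its multiplicity in a
representation of finite length is the multiplicity of the tensor product of its
letters in the corresponding normalized Jacquet module. Every irreducible
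representation contains some word. We recall two facts from \cite{Zel}.
\begin{itemize}
\item[(Z1)] The multiplicity of a word does not change if two adjacent letters $c,c'$
with $c'\ne c\nu^{\pm1}$ are exchanged.
\item[(Z2)] Each ordering of a segment $\Delta$ occurs in exactly one irreducible
representation, and occurs there once. The words of $\pi_i(\Delta)$ are the orderings
which begin with $c_i$ and all of whose initial subwords form segments.
\end{itemize}

Our input on the cohomology is the following theorem. It is stated in \cite{HT} for
the vanishing cycles of the Lubin--Tate tower. We have applied Poincar\'e duality and
our convention for the action of $G$.

\begin{fact}[{\cite[Thm.~VII.1.5]{HT}}]
For $\ell\ne p$ and every segment $\Delta$,
\begin{equation}\label{euler}
\sum_j(-1)^j\big[\Hb^j[\Delta]\big]
=\sum_{i=0}^{e-1}(-1)^i\big[\pi_i(\Delta)\otimes\rec(c_i)\big].
\end{equation}
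\end{fact}

By Corollary \ref{indep}, formula \eqref{euler} also holds for $\ell=p$. From now on
$\ell$ is arbitrary.

\begin{prop}\label{cusp}
If $e>1$, no $\Hb^j[\Delta]$ has a supercuspidal subquotient. If $\Delta=\{c\}$, the
supercuspidal part of $\Hb^j[\Delta]$ is $c\otimes\rec(c)$ for $j=0$, and is zero for
$j\neq0$.
\end{prop}

\begin{proof}
Combine \eqref{euler} with Proposition \ref{finite}.
\end{proof}

Even for $e=1$, this does not yet exclude non-supercuspidal constituents.

\subsection{The other constituents}

\ali For a word $x$ and an irreducible representation $\sigma$ of $W$, let
$m(\Delta;x,\sigma)\in\N[T]$ be the polynomial whose $j$-th coefficient is the
multiplicity of $x\otimes\sigma$ in the Jacquet module of $\Hb^j[\Delta]$. We say that
$x$ \emph{occurs for} $\Delta$ if this polynomial is nonzero for some $\sigma$. The
value $m(\Delta;x,\sigma)(-1)$ is given by \eqref{euler} and (Z2).

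\begin{lemma}\label{recursion}
For segments $\Delta,\Delta'$ and a letter $c$, there are Laurent polynomials
$z(\Delta;\Delta',c)\in\N[T^{\pm1}]$, almost all zero for fixed $\Delta$, such that
for all $x$ and $\sigma$
\begin{equation}\label{rec}
m(\Delta;xc,\sigma)=\sum_{\Delta'}z(\Delta;\Delta',c)\,m(\Delta';x,\sigma).
\end{equation}
\end{lemma}

\begin{proof}
Consider the functor $V\mapsto\bigoplus_j(\Hb_b^j\otimes V)_{D_b^\times}$ on smooth
representations of $D_b^\times$. It is exact, because $\Hb^j_b$ is compactly induced
from $\OO_{D_b}^\times$. By \eqref{euler} it kills no irreducible representation, and
hence no nonzero representation. Corollary \ref{jacquet} and Proposition \ref{finite}
now show that $\bigoplus_j\Zb^j[\rho_\Delta]$ has finite length over
$D_b^\times\times G_a$.

The endomorphism algebra of this module is finite-dimensional, and $W$ maps to
unipotent elements of it. By Kolchin's theorem, the module has a $W$-stable
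composition series with trivial action of $W$ on the quotients. Let the $j$-th
coefficient of $z(\Delta;\Delta',c)$ be the multiplicity of
$\rho_{\Delta'}^\vee\otimes c$ in $\Zb^j[\rho_\Delta]$. Here $b$ and $a$ are the sizes
of $\St(\Delta')$ and $c$, and we set $z=0$ if $b+a\neq d$. Then \eqref{rec} follows
from Corollary \ref{jacquet} and the transitivity of Jacquet functors.
\end{proof}

All coefficients in \eqref{rec} are nonnegative. So if $z(\Delta;\Delta',c)\ne0$ and
$x$ occurs for $\Delta'$, then $xc$ occurs for $\Delta$.

\begin{lemma}\label{first}
If $m(\Delta;x,\sigma)\ne0$, then $\sigma$ is the parameter of the first letter of
$x$. Consequently, if $xc$ occurs for $\Delta$, then one of $c$, $c\nu$, $c\nu^{-1}$
is a letter of $x$.
\end{lemma}

\begin{proof}
For a word of length one, the first assertion is Proposition \ref{cusp}. The general
case follows from \eqref{rec} by induction on the length. Now suppose that
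$m(\Delta;xc,\sigma)\neq0$ and that none of the three letters is in $x$. By (Z1),
$m(\Delta;cx,\sigma)\ne0$. So $c$ and the first letter of $x$ have the same parameter
$\sigma$, which contradicts the injectivity of $\rec$.
\end{proof}

\begin{lemma}\label{edges}
If $z(\Delta;\Delta',c)\ne0$, then $\Delta$ is the disjoint union of $\Delta'$ and
$\{c\}$.
\end{lemma}

\begin{proof}
Write $\Delta=\{c_0,\dots,c_{e-1}\}$ and $\Delta'=\{c'_0,\dots,c'_{r-1}\}$. Put
$x=c_0\cdots c_{e-1}$ and $x'=c'_0\cdots c'_{r-1}$. By \eqref{euler}, $x'$ occurs for
$\Delta'$, so $x'c$ occurs for $\Delta$. By Lemma \ref{first},
\[
c=c'_k\qquad\text{for some }k\text{ with }-1\le k\le r .
\]

To show that $\Delta$ lies on the same line, we pass to a tower of larger dimension.
Put $\Delta^+=\Delta\cup\{c_e\}$ and $\sigma=\rec(c_0)$, and evaluate \eqref{rec} for
$m(\Delta^+;xc_e,\sigma)$ at $T=-1$. The left side is $1$. On the right side,
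$m(\Delta'';x,\sigma)(-1)$ is $1$ for $\Delta''=\Delta$ and $0$ for every other
segment. Hence $z(\Delta^+;\Delta,c_e)\neq0$, and the word $x'c\,c_e$ occurs for
$\Delta^+$. By Lemma \ref{first}, $c_e$ lies on the line of $\Delta'$.

Comparing sizes, we get $\Delta=\{c'_u,\dots,c'_{u+r}\}$ for some $u\in\Z$. The
product of the central characters of the letters of $x'c$ is the central character of
$\rho_\Delta$, by \ref{twist}. Comparing exponents gives
\[
\big(0+\dots+(r-1)\big)+k=u+\dots+(u+r),
\qquad\text{that is,}\qquad k=r+(r+1)u .
\]
Since $-1\le k\le r$, the pair $(u,k)$ is $(0,r)$ or $(-1,-1)$. In both cases
$\Delta=\Delta'\sqcup\{c\}$.
\end{proof}

\begin{prop}\label{constituents}
Every irreducible subquotient of the $G\times W$-module $\Hb^j[\Delta]$ is one of the
$\pi_i(\Delta)\otimes\rec(c_i)$. Let $P_{\Delta,i}\in\N[T]$ be the polynomial whose
$j$-th coefficient is the multiplicity of this module in $\Hb^j[\Delta]$. Then
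$P_{\Delta,i}(-1)=(-1)^i$. If $e\ge2$, there are $\alpha,\beta\in\N[T^{\pm1}]$,
depending only on $\Delta$, such that
\begin{equation}\label{ab}
P_{\Delta,i}=\beta\,P_{\Delta\setminus\{c_{e-1}\},\,i}\quad(i\le e-2),\qquad
P_{\Delta,i}=\alpha\,P_{\Delta\setminus\{c_0\},\,i-1}\quad(i\ge1).
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{cusp}, formula \eqref{rec}, Lemma \ref{edges} and induction on the
length, every word occurring for $\Delta$ is an ordering of $\Delta$ whose initial
subwords form segments. Let $\pi\otimes\sigma$ be an irreducible subquotient, and
choose a word of $\pi$, with first letter $c_i$. Then $\pi=\pi_i(\Delta)$ by (Z2), and
$\sigma=\rec(c_i)$ by Lemma \ref{first}. The value at $-1$ is given by \eqref{euler}.

By (Z2), $P_{\Delta,i}=m(\Delta;x,\rec(c_i))$ for any word $x$ of $\pi_i(\Delta)$. If
$i\le e-2$ we can choose $x$ ending in $c_{e-1}$, and if $i\ge1$ we can choose it
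ending in $c_0$. So \eqref{rec} and Lemma \ref{edges} give \eqref{ab}, with
$\beta=z(\Delta;\Delta\setminus\{c_{e-1}\},c_{e-1})$ and
$\alpha=z(\Delta;\Delta\setminus\{c_0\},c_0)$.
\end{proof}

\subsection{The proof of Theorem A}

It remains to show that $P_{\Delta,i}=T^i$. Assume that $\rho=\rho_\Delta$ is trivial
on $\varpi^\Z(1+\Pi^n\OO_D)$, and write $\pi_i=\pi_i(\Delta)$ and $P_i=P_{\Delta,i}$.

\ali Let $\Gamma\subset\Gb$ be a torsion-free discrete cocompact subgroup; such groups
exist by \cite{BH}. The quotient $\Gamma\backslash\Omega^{d-1}$ is a smooth projective
variety \cite{Mus}. Hence so is its finite \'etale cover $Y=\Gamma\backslash X_n$,
which is defined over $K$ and has a $D^\times$-invariant ample class. Put
\[
\Yb^j[\rho]=\Hom_{D^\times}\big(\rho,H^{d-1+j}(Y)\big)\big(\tfrac{d-1}2\big).
\]
By (H3) we have $W$-equivariant isomorphisms
\begin{equation}\label{HL}
\Yb^{-j}[\rho]\cong\Yb^j[\rho](j)\quad(j\ge0),\qquad
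\Yb^j[\rho]^*\cong\Yb^{-j}[\rho^\vee].
\end{equation}
Descent along $X_n\to Y$ gives a $W$-equivariant spectral sequence
\begin{equation}\label{HS}
H_k(\Gamma,\Hb^j[\rho])\Longrightarrow\Yb^{j-k}[\rho],
\end{equation}
whose differentials go from $(k,j)$ to $(k-r,j-r+1)$, for $r\ge2$.

Fix a geometric Frobenius in $W$. Since $\St(\Delta)$ has unitary central character,
the eigenvalues of this element on $\rec(c_i)$ have absolute value $q^{i-(e-1)/2}$.
For $i\in\Z$, a subscript $(i)$ denotes the sum of the generalized eigenspaces for the
eigenvalues of this absolute value. By Proposition \ref{constituents}, all
$G$-constituents of $\Hb^j[\rho]_{(i)}$ are isomorphic to $\pi_i$. The sequence
\eqref{HS} splits according to $i$. In particular, $\Yb^j[\rho]_{(i)}=0$ for $i<0$.

\begin{lemma}\label{homology}
Suppose that $e\ge2$. Let $\mu$ and $\mu'$ be the multiplicities of $\pi_0$ and
$\pi_{e-1}$ in $C^\infty(\Gamma\backslash\Gb)$. Then
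\[
\sum_k\dim H_k(\Gamma,\pi_i)\,T^{-k}=\mu\,T^{-i}+\mu'\,T^{-(e-1-i)},
\qquad \mu+(-1)^{e-1}\mu'>0 .
\]
The numbers $\mu,\mu'$ are the same for $\rho$ and for $\rho^\vee$.
\end{lemma}

\begin{proof}
By Shapiro's lemma, $H_k(\Gamma,\pi_i)$ is dual to
$\Ext^k_{\Gb}(\pi_i,C^\infty(\Gamma\backslash\Gb))$. The representation
$C^\infty(\Gamma\backslash\Gb)$ is self-dual, and is a direct sum of irreducible
unitary representations with finite multiplicities. Only those with cuspidal support
$\Delta$ contribute, and by \cite{Tad} these can only be $\pi_0$ and $\pi_{e-1}$. By
\cite[\S2.1]{Dat},
\begin{equation}\label{ext}
\dim\Ext^k_{\Gb}(\pi_i,\pi_{i'})=
\begin{cases}1&\text{if }k=|i-i'|,\\0&\text{otherwise.}\end{cases}
\end{equation}
This proves the formula and the last assertion. The Schneider--Stuhler resolution of
the discrete series representation $\pi_0$ is a finite free resolution over
$\CC[\Gamma]$. Its Euler characteristic is $\mathrm{vol}(\Gamma\backslash\Gb)$ times
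the formal degree of $\pi_0$ \cite[III.4]{SS97}. This gives the inequality.
\end{proof}

\begin{lemma}\label{degree}
If $H_0(\Gamma,\pi_i)\ne0$, then $\deg P_i\le i$.
\end{lemma}

\begin{proof}
Let $j=\deg P_i\geq0$. The $G$-module $\Hb^j[\rho]_{(i)}$ has $\pi_i$ as a quotient,
so its $\Gamma$-coinvariants are nonzero. In the part $(i)$ of \eqref{HS}, the term
$(0,j)$ is the source of no nonzero differential. By the maximality of $j$, it is the
target of none. Hence $\Yb^j[\rho]_{(i)}\ne0$. By \eqref{HL},
$\Yb^{-j}[\rho]_{(i-j)}\ne0$, so $i-j\ge0$.
\end{proof}

\begin{theo}\label{main}
For every prime $\ell$ and every segment $\Delta=\{c_0,\dots,c_{e-1}\}$, we have
\[
\Hb^i[\Delta]\cong
\begin{cases}
\pi_i(\Delta)\otimes\rec(c_i)&\text{if }0\le i\le e-1,\\
0&\text{otherwise.}
\end{cases}
\]
\end{theo}

\begin{proof}
We show that $P_i=T^i$, by induction on $e$. This says that each $\Hb^i[\Delta]$ has
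only the stated constituent, with multiplicity one, so it proves the theorem. By
\ref{twist} we may assume that $\rho(\varpi)=1$. The case $e=1$ follows from
Propositions \ref{cusp} and \ref{constituents}.

Let $e=2$, and put $g=d/2=\dim\rec(c_i)$. By Lemma \ref{homology}, $\mu>0$. By Lemma
\ref{degree}, $P_0$ is constant, so $P_0=P_0(-1)=1$. The same holds for $\rho^\vee$,
and \eqref{HS} gives
\[
\sum_j\dim\Yb^j[\rho^\vee]_{(0)}\,T^j=g\,(\mu+\mu'T^{-1}).
\]
By \eqref{ext}, $\Hb^j[\rho]_{(1)}$ is a direct sum of copies of $\pi_1$. The sequence
\eqref{HS} degenerates, because only $k=0,1$ contribute. Hence
\[
\sum_j\dim\Yb^j[\rho]_{(1)}\,T^j=g\,P_1(T)\,(\mu T^{-1}+\mu').
\]
By \eqref{HL}, $\Yb^j[\rho]_{(1)}$ is dual to $\Yb^{-j}[\rho^\vee]_{(0)}$. Therefore
$P_1(T)(\mu T^{-1}+\mu')=\mu+\mu'T$, and so $P_1=T$.

Let $e\ge3$. By \eqref{ab} and the induction hypothesis, $P_i=\beta T^i$ for
$i\le e-2$, and $P_i=\alpha T^{i-1}$ for $i\ge1$. Both formulas apply to $i=1$, so
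$\alpha=\beta T$. Thus $P_i=T^iP_0$ for all $i$. By Lemma \ref{homology}, one of
$\mu,\mu'$ is nonzero. So Lemma \ref{degree} applies to $i=0$ or to $i=e-1$, and in
either case it shows that $P_0$ is constant. Hence $P_0=P_0(-1)=1$.
\end{proof}

The isomorphisms of Theorem A follow from \eqref{finitelevel}. On each isotypic
component the Frobenius eigenvalues have a single absolute value, so the monodromy
operator vanishes. The corollary in the introduction follows from the Hyodo--Kato
isomorphism (see \ref{real}). Since the Lubin--Tate spaces are also quotients of
$\M_d$, Theorem \ref{main} and Lemma \ref{torsor} compute their cohomology as well.

\begin{coro}
For every $\Gamma$, the semisimplification of the $W$-module $\Yb^j[\rho]$ is
$\bigoplus_iH_{i-j}(\Gamma,\pi_i)\otimes\rec(c_i)$. In particular, in each degree, the
Hyodo--Kato and $\ell$-adic cohomology groups of $\Gamma\backslash X_n$ have the same
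semisimplification as $D^\times\times W$-modules.
\end{coro}

\begin{proof}
By Theorem \ref{main}, the part $(i)$ of \eqref{HS} is concentrated in the row $j=i$.
So the spectral sequence degenerates.
\end{proof}

\noindent\textsc{Remark.} For $\ell\ne p$, Dat \cite{Dat} also determined the
monodromy operator on the cohomology \emph{complex}, in the derived category of
$G$-modules, where it does not vanish. We do not prove the Hyodo--Kato analogue of
that refinement.

\end{document}
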